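# The symmetric group is maximal in the quantum permutation group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the maximality conjecture of Banica and Bichon: for every $N$, no compact quantum group lies strictly between $S_N$ and $S_N^+$. It follows that the universal flat matrix model of Banica and Nechita is inner faithful for all $N\ge4$. The main tool is a spectral gap theorem for subfactor planar algebras. It also shows that every 4-supertransitive standard invariant of index greater than 4, other than Temperley–Lieb, has property (T).

## 1. Introduction

Let $S_N^+$ be Wang's quantum permutation group [Wa], with magic unitary $u$ and main character $\chi=\sum_i u_{ii}$. Banica and Nechita [BN] conjectured that the universal flat model $C(S_N^+)\to M_N(C(\mathcal X_N))$ is inner faithful. Here $\mathcal X_N$ is the space of $N\times N$ magic unitaries whose entries are rank one projections. The Hopf image of this model lies between $S_N$ and $S_N^+$, so their conjecture is an instance of the *maximality conjecture* [BB1], which we prove.

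**Theorem A.** *For every $N$, if $S_N\subset G\subset S_N^+$ is a compact quantum group, then $G=S_N$ or $G=S_N^+$.*

**Previous results.** Theorem A is trivial for $N\le3$. It was proved for $N=4$ in [BB1], and for $N=5$ in [Ba2, Theorem 7.10] using the classification of subfactors of index 5. We quote these cases and prove the theorem for $N\ge6$, where no case was known.

It was known that a counterexample cannot be easy [BCS], and cannot have easiness level two [Ba2] or three [Mc]. It must also have the same moments as $S_N^+$ up to order five (Freslon–Speicher, see [Mc]) and order six (McCarthy [Mc], with computer assistance). Brannan, Chirvasitu and Freslon [BCF] proved inner faithfulness of the flat model for $N\le5$ and $N\ge10$, and observed that maximality would imply it in general.

**The spectral gap.** Define the *level* $k$ of a subfactor planar algebra $P$ to be the least $m$ such that $P_m$ is larger than the Temperley–Lieb space $TL_m$. Thus $P$ is exactly $(k-1)$-supertransitive. Let $\mathcal C$ be the even part of $P$, generated by the two-string object $X_2$. Let $\mathcal A$ be either of the following algebras, and let $\chi\in\mathcal A$ be the character of $X_2$:

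* the universal C\*-algebra $C_u(\mathcal C)$ of Popa and Vaes [PV];
* the universal C\*-algebra $C(G)$, when $\mathcal C$ is a full tensor subcategory of $\operatorname{Rep}G$ and $G$ is of Kac type.

**Theorem B.** *Suppose that $P$ has index $N>4$, not necessarily an integer, and finite level $k$.*

1. *If $k\ge5$, then $N$ is isolated in the spectrum of $\chi$. In particular $\mathcal C$ has property (T).*
2. *If $k\ge7$ and $N\ge6$, then the spectrum of $\chi$ does not meet $\left[\frac{N+3}2,N\right)$.*

A transposition puts $N-2$ in the spectrum. For $N\ge7$, Theorem B therefore excludes all levels $k\ge7$ at once. The case $N=6$ needs two further arguments, one about principal graphs and one arithmetic.

**Corollary C.**

1. *For $N\ge4$ the universal flat model is inner faithful. More generally, take a probability measure on $\mathcal X_N$ whose support is invariant under row permutations and contains a matrix with noncommuting entries. The resulting model is inner faithful, and the truncated moments $c_p^r$ of [BN] converge to the Catalan numbers as $r\to\infty$.*
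2. *If $N\ge9$ and $A_N\subset G\subset S_N^+$, then $G$ is $A_N$, $S_N$ or $S_N^+$. Thus there is no quantum alternating group in these degrees.*
3. *For $n\ge3$, the half-liberated orthogonal group $O_n^*$ is maximal in $O_n^+$.*

Part 3 complements the maximality of $O_n\subset O_n^*$ proved in [BBCC]. We do not address convergence of the Sinkhorn algorithm of [BN].

**Idea of the proof.** At level $k$, the Jones–Wenzl projection $f_{k-1}$ embeds in $f_{k+1}$. A spectral value $t<N$ close to $N$ assigns different normalized characters to these two objects. We express the difference as the value of a functional on a $(k+1)$-box, rotate the box by a quarter turn, and apply the Cauchy–Schwarz inequality. The rotated box has small operator norm, because all irreducible objects on which it acts have large dimension. The resulting bound is smaller than the difference.

This is inspired by Żuk's criterion for property (T) [Zu] (see [VV] for a quantum version) and by Jones's quadratic tangles [J2]. No computer calculation is used.

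## 2. Preliminaries

Let $P$ be a subfactor planar algebra [J1] with loop value $\delta=q+q^{-1}$, where $q>1$, and index $N=\delta^2$. Put
$$c=q-q^{-1},\qquad [j]=\frac{q^j-q^{-j}}c,\qquad \{j\}=q^j+q^{-j}=[j+1]-[j-1].$$
The number $[j]$ is a polynomial in $\delta$. We write $[j]_s$ for its value at $s$.

Let $X_m$ denote $m$ parallel strings, so that $\operatorname{End}(X_m)=P_m$. There are two shadings, which we usually suppress. We write $\operatorname{Tr}$ for the diagrammatic trace and $\|T\|^2=\operatorname{Tr}(T^*T)$. The cup-cap diagrams $e_j$ satisfy $e_j^2=\delta e_j$.

The Jones–Wenzl projection $f_m\in\operatorname{End}(X_m)$ has trace $[m+1]$ and satisfies
$$f_m\otimes1=f_{m+1}+\frac{[m]}{[m+1]}(f_m\otimes1)e_m(f_m\otimes1).\tag{1}$$
The last term is a projection equivalent to $f_{m-1}$. In the diagram basis, the coefficient of $e_1\cdots e_{m-1}$ in $f_m$ is $(-1)^{m-1}/[m]$; see [Mo].

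A box is *uncappable* if capping any two cyclically adjacent legs gives zero. For an element of $\operatorname{End}(f_m)$, this means that its left and right partial traces vanish. Rotation preserves uncappability and the norm $\|\cdot\|$.

Suppose that $P$ has finite level $k\geq2$. Let $E$ be the space of uncappable $k$-boxes of a given shading. We use three facts.

**(F1)** If $i+j<2k$, then $\operatorname{Hom}(f_i,f_j)$ is $\mathbb C f_i$ for $i=j$ and is zero otherwise. This holds because the space is the same as in Temperley–Lieb.

**(F2)** $E$ is nonzero and consists of the traceless elements of $\operatorname{End}(f_k)$. Indeed, $E$ is the orthogonal complement of $TL_k$, since $P_{k-1}=TL_{k-1}$. Moreover, the partial traces of an element of $\operatorname{End}(f_k)$ are multiples of $f_{k-1}$.

**(F3)** Every nonzero projection $p\le f_k$ has $\operatorname{Tr}p\ge[k]/\delta$. Indeed, $p\le f_{k-1}\otimes1$, so by Frobenius reciprocity $p\otimes1$ contains the irreducible object $f_{k-1}$.

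Now let $G\subset S_N^+$ be transitive, with $N\ge5$. The spaces $P_m=\operatorname{Fix}(u^{\otimes m})$ form a subfactor planar algebra of index $N$, with $\mathcal C=\operatorname{Rep}G$ and $X_2=u$ [Ba1]. Up to scalars, a cap either sums over one coordinate or sets two adjacent coordinates equal. The space $TL_m$ is spanned by the noncrossing partition vectors, and the $m$-box space of $S_N$ is spanned by all partition vectors. By Tannaka–Krein duality, $G=S_N^+$ if and only if $k=\infty$. The Haar state satisfies $h(\chi^m)=\dim P_m$.

## 3. Weights

For $T\in\operatorname{Hom}(X_{2b},X_{2a})$, write $X_{2a}=Y\bar Y$ and $X_{2b}=Z\bar Z$. Define the *quarter turn*
$$T^\circ=(\mathrm{cap}_{\bar YY}\otimes1_{\bar YZ})\,(1_{\bar Y}\otimes T\otimes1_Z)\,(1_{\bar YZ}\otimes\mathrm{cup}_{\bar ZZ})\ \in\operatorname{End}(\bar YZ)=\operatorname{End}(X_{a+b}),$$
using nested caps and cups. In pictures, the left $a$ output strings are bent down and the right $b$ input strings are bent up.

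**Definition.** A *weight with parameter* $t=s^2$, where $s>0$, is a family of linear functionals $\omega$ on the spaces $\operatorname{End}(X_m)$, of both shadings, with the following properties.

* **(W1)** $\omega(ST)=\omega(TS)$ whenever both products are defined.
* **(W2)** $\omega(1_{X_0})=1$ and $\omega(T\otimes1)=\omega(1\otimes T)=s\,\omega(T)$.
* **(W3)** $\sum_{i,j}\omega(T_{ij}^\circ)\ge0$ for every positive matrix of morphisms $T_{ij}\in\operatorname{Hom}(X_{2a_j},X_{2a_i})$.

**Lemma 1.** *Every $t>0$ in the spectrum of $\chi\in\mathcal A$ is the parameter of a weight.*

*Proof.* For $Y\in\mathcal C$ and $T\in\operatorname{End}(Y)$, put
$$\operatorname{ch}(T)=\sum_{W\in\operatorname{Irr}\mathcal C}\operatorname{tr}\big(T|_{\operatorname{Hom}(W,Y)}\big)\,\chi_W\in\mathcal A ,$$
where $\operatorname{tr}$ is the ordinary trace and $\chi_W$ is the character of $W$. This map is tracial and is multiplicative under tensor products.

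We claim that $\sum\operatorname{ch}(T_{ij}^\circ)\ge0$ for every positive matrix $T_{ij}\in\operatorname{Hom}(Y_j\bar Y_j,Y_i\bar Y_i)$ with $Y_i\in\mathcal C$. For $\mathcal A=C(G)$, we have $\operatorname{ch}(T)=(\operatorname{tr}\otimes\mathrm{id})((T\otimes1)u^Y)$. In orthonormal bases this gives
$$\sum_{i,j}\operatorname{ch}(T_{ij}^\circ)=\sum_{i,j}\sum_{a,b,a',b'}(T_{ij})_{ab,a'b'}\,(u^{Y_i}_{ab})^*\,u^{Y_j}_{a'b'}\ge0 .$$
This is the only case needed for Theorem A and Corollary C. For $\mathcal A=C_u(\mathcal C)$, factor $(T_{ij})=R^*R$ and cut the annular closure between $R^*$ and $R$. This writes the element as a sum of terms $\xi^*\xi$ in the tube algebra. It is positive because admissible representations are restrictions of representations of the tube algebra [GJ].

Choose a state $\varphi$ with $\varphi((\chi-t)^2)=0$, so that $\varphi(\chi a)=\varphi(a\chi)=t\varphi(a)$ for all $a$. Put $\omega=\varphi\circ\operatorname{ch}$ on boxes whose two outer regions are unshaded. For other boxes, add one string on each shaded side and divide by $s$ for each added string. Then (W1) and (W2) hold. The claim gives (W3) when the outer and middle regions of every $X_{2a_i}$ are unshaded.

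The general case reduces to this one in two steps. If the outer regions are shaded, replace each $T_{ij}$ by $1\otimes T_{ij}\otimes1$. Its quarter turn is $\iota T_{ij}^\circ\iota^*$, where $\iota$ inserts a cup, so every term is multiplied by $\delta$.

Next, if the middle region of $X_{2a_i}$ is shaded, let $\kappa_i$ be $s^{-1}$ times the insertion of a cup there. Otherwise let $\kappa_i=1$. After the quarter turn, such a cup becomes an outer through string. Hence $\omega((\kappa_iT_{ij}\kappa_j^*)^\circ)=\omega(T_{ij}^\circ)$. Both replacements preserve positivity of the matrix. ∎

Fix a weight $\omega$, and write $s=\mu+\mu^{-1}$. Equation (1) gives $\omega(f_m)=[m+1]_s$. Put
$$\gamma_a=\omega(f_{2a}^\circ),\qquad M=\frac{(N-2)^2-t}{(N-1)(N-2)}.$$
The next formula belongs to annular Temperley–Lieb theory (compare [JR]). We include a proof.

**Lemma 2.** *We have*
$$\gamma_a=\frac{[a]!^2}{[2a]!}\prod_{j=1}^a(\{j\}^2-t).$$
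*If $4\le t<N$, then $0<\gamma_a\le q\gamma_{a-1}$ for $a\geq1$, and $\gamma_a\le(N-t)Mq^{a-2}$ for $a\ge2$.*

*Proof.* Every nonidentity diagram factors through fewer strings. By induction, (W1) and (W2) therefore determine $\omega$ on $TL$, and we may compute in any model.

Let $\mathbb C^2$ have orthonormal basis $|+\rangle,|-\rangle$. Take the cup to be $q^{1/2}|{+-}\rangle+q^{-1/2}|{-+}\rangle$ and the cap to be its adjoint. With $D=\operatorname{diag}(\mu,\mu^{-1})$, the functionals $T\mapsto\operatorname{tr}(TD^{\otimes m})$ satisfy (W1) and (W2).

For a word $w$ in the signs $\pm1$, let $|w|$ be its sum and let $\bar w$ be the reversed, negated word. For a Temperley–Lieb element $T\in\operatorname{End}(X_{2a})$, the definition of $T^\circ$ gives
$$\omega(T^\circ)=\sum_{w,z\in\{\pm\}^a}(\mu^{-1}q^{-1/2})^{|w|}(\mu q^{-1/2})^{|z|}\,\langle w\bar w|T|z\bar z\rangle .$$
On words of sum zero, $f_{2a}$ is the orthogonal projection onto the common kernel of the caps. This kernel is spanned by $\zeta=\sum_w(-q)^{\operatorname{inv}(w)}|w\rangle$, where $\operatorname{inv}(w)$ counts pairs in which a minus precedes a plus. The Gaussian binomial formula gives $\langle\zeta,\zeta\rangle=q^{a^2}[2a]!/[a]!^2$.

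Enclosing a word of sum zero and length $2j-2$ by $(+,-)$ adds no inversions, and enclosing it by $(-,+)$ adds $2j-1$. Hence
$$\sum_z\lambda^{|z|}\zeta_{z\bar z}=\prod_{j=1}^a(\lambda-q^{2j-1}\lambda^{-1}).$$
The product of the values at $\lambda=\mu^{\pm1}q^{-1/2}$ is $q^{a^2}\prod_j(\{j\}^2-t)$. This proves the formula.

In particular $\gamma_2=(N-t)M$. For $4\le t<N$ and $r=q^{-2a}$,
$$0<\frac{\gamma_a}{\gamma_{a-1}}=\frac{[2a]}{[2a-1]}\Big(1-\frac t{\{a\}^2}\Big)\le\frac q{1-r}\Big(\frac{1-r}{1+r}\Big)^2\le q.\qquad∎$$

Assume from now on that $t<N$. By (W3), $\psi(T)=\omega(T^\circ)/\gamma_a$ is a state on $\operatorname{End}(f_{2a})$.

**Lemma 3.** *Let $S\in\operatorname{End}(X_{a+b})$ be uncappable, and let $\hat S\in\operatorname{Hom}(f_{2b},f_{2a})$ be its rotation with $\hat S^\circ=S$. Suppose that, for one of $f_{2a}$ and $f_{2b}$, all nonzero subprojections have trace at least $d$. Let $p$ be the range projection or the support projection of $\hat S$. Then*
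$$|\omega(S)|^2\le\psi(p)\,\frac{\gamma_a\gamma_b}d\,\|S\|^2 .$$

*Proof.* Considering the top spectral projection of $\hat S^*\hat S$ or $\hat S\hat S^*$ gives $\|\hat S\|_{\rm op}^2\le\|S\|^2/d$. If $p$ is the range projection, then
$$\begin{pmatrix}p&\hat S\\ \hat S^*&\|\hat S\|_{\rm op}^2f_{2b}\end{pmatrix}\ge0 .$$
By (W3), applying $T\mapsto\omega(T^\circ)$ entrywise gives a positive scalar matrix. Its determinant is nonnegative, which proves the assertion. The case of the support projection is symmetric. ∎

## 4. The main inequality

Assume $5\le k<\infty$, and fix a shading of $X_{k+1}$. For $S,S'\in E$ of the appropriate opposite shadings, put
$$\alpha(S)=f_{k+1}(S\otimes1)f_{k+1},\qquad\beta(S')=f_{k+1}(1\otimes S')f_{k+1}.$$

**Lemma 4.** *These elements are traceless. Every weight satisfies $\omega(\alpha(S))=s\,\omega(S)$ and $\omega(\beta(S'))=s\,\omega(S')$. Moreover,*
$$\|\alpha(S)+\beta(S')\|^2\ge\frac{\{k+1\}-2}{[k+1]}\big(\|S\|^2+\|S'\|^2\big).\tag{2}$$
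*A traceless element of $\operatorname{End}(f_{k+1})$ orthogonal to the images of $\alpha$ and $\beta$ is uncappable.*

*Proof.* Put $\tilde S=S\otimes1$ and $p=f_k\otimes1-f_{k+1}$. Since $e_k\tilde Se_k=0$, equation (1) gives $p\tilde Sp=0$. Thus
$$\alpha(S)=\tilde S-p\tilde S-\tilde Sp .$$
The last two terms vanish under both $\operatorname{Tr}$ and $\omega$. This proves the first two assertions for $\alpha$. Also,
$$\|\alpha(S)\|^2=\Big(\delta-\frac{2[k]}{[k+1]}\Big)\|S\|^2=\frac{\{k+1\}}{[k+1]}\|S\|^2 .$$
The same statements hold for $\beta$ by symmetry.

The inner product of $\alpha(S)$ and $\beta(S')$ is $\operatorname{Tr}((1\otimes S'^*)\alpha(S))$. The term $\tilde S$ contributes zero, since the left partial trace of $S$ vanishes. The term $p\tilde S$ gives
$$\frac{[k]}{[k+1]}\operatorname{Tr}\big((1\otimes S'^*)(f_k\otimes1)e_k\tilde S\big).$$
Expand $f_k$ in diagrams. Every diagram except $e_1\cdots e_{k-1}$ puts a cap on $S$ or on $S'^*$. That diagram has coefficient $\pm1/[k]$, and it gives the inner product of $S'$ with a one-click rotation of $S$. So this term has modulus at most $\|S\|\|S'\|/[k+1]$. The same holds for $\tilde Sp$, and (2) follows.

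Finally, the partial traces of a traceless element of $\operatorname{End}(f_{k+1})$ lie in $E$, by (F2). Orthogonality to the images of $\alpha$ and $\beta$ says that they are also orthogonal to $E$. Hence they vanish. ∎

**Proposition 5.** *Suppose that $5\le k<\infty$, and that there is a weight with $4\le t<N$ and $2t\ge N-2$. Put*
$$C=\frac{2t[k+1]}{\{k+1\}-2}=\frac{2t}c\cdot\frac{q^{k+1}+1}{q^{k+1}-1},\qquad 
B=\begin{cases}C+q,&k\text{ odd},\\ C\,[k]/[k-1],&k\text{ even}.\end{cases}$$
*Then*
$$\big([k]_s[k]+[k-2]_s[k-2]\big)^2\le M^2q^{k-4}\{k+1\}[k+2]\,B.\tag{3}$$

*Proof.* Rotate a nonzero element of $E$ to a morphism $V:f_{k-1}\to f_{k+1}$. Since $f_{k-1}$ is irreducible, we may scale $V$ to be an isometry. Put
$$y=\frac{VV^*}{[k]}-\frac{f_{k+1}}{[k+2]} .$$
Then
$$\operatorname{Tr}y=0,\qquad\|y\|^2=\frac{\{k+1\}}{[k][k+2]},\qquad\omega(y)=\frac{[k]_s}{[k]}-\frac{[k+2]_s}{[k+2]}.\tag{4}$$
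The recurrence $[j+2]_s+[j-2]_s=(t-2)[j]_s$, and its analogue for $[j]$, give
$$[k]_s[k+2]-[k+2]_s[k]=(N-t)\sum_{\substack{1\le j\le k\\ j\equiv k\ (2)}}[j]_s[j].\tag{5}$$
All summands are positive, because $s\ge2$.

By Lemma 4, we can write $y=\alpha(S)+\beta(S')+z$, where $z$ is uncappable and orthogonal to $y-z$. The same lemma gives
$$\omega(y)=s\,\omega(S)+s\,\omega(S')+\omega(z),\qquad s(\|S\|+\|S'\|)\le\sqrt C\,\|y-z\|.\tag{6}$$

*Case $k=2l+1$.* Put $K=\gamma_{l+1}\gamma_l/[k]$. Apply Lemma 3 with $b=l$, so that $f_{2b}=f_{k-1}$ is irreducible of trace $[k]$. Using $\gamma_{l+2}\le q\gamma_{l+1}$, we get
$$|\omega(S)|^2\le K\|S\|^2,\qquad|\omega(S')|^2\le K\|S'\|^2,\qquad|\omega(z)|^2\le qK\|z\|^2 .$$
By (6) and the Cauchy–Schwarz inequality, $|\omega(y)|^2\le(C+q)K\|y\|^2$.

*Case $k=2l$.* Put $K=\gamma_{l+1}\gamma_{l-1}/[k-1]$. Define $\theta$ by $|\omega(z)|^2=\theta\delta K\|z\|^2$, with $\theta=0$ if $z=0$.

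Rotate $z$ and $S$ with $a=l+1$. We get $\hat z:f_k\to f_{k+2}$ and $\hat S:f_{k-2}\to f_{k+2}$. The targets have the same shading, since $z$ and $S$ have the same leftmost shading. The range projections $p$ of $\hat z$ and $p'$ of $\hat S$ are orthogonal, because $\operatorname{Hom}(f_k,f_{k-2})=0$ by (F1).

Use Lemma 3, (F3), $\gamma_l\le q\gamma_{l-1}$ and $q[k-1]\le[k]$ to obtain
$$|\omega(z)|^2\le\psi(p)\frac{\delta\gamma_{l+1}\gamma_l}{[k]}\|z\|^2\le\psi(p)\,\delta K\|z\|^2 .$$
Thus $\theta\le\psi(p)\le1-\psi(p')$, and Lemma 3 gives $|\omega(S)|^2\le(1-\theta)K\|S\|^2$. The mirror argument, with $b=l+1$ and support projections, gives the same bound for $S'$. By (6),
$$|\omega(y)|^2\le\big((1-\theta)C+\theta\delta\big)K\|y\|^2\le CK\|y\|^2 .$$
Here $C\ge\delta$ because $2t\ge N-2>\delta c$.

In both cases Lemma 2 yields $|\omega(y)|^2\le(N-t)^2M^2q^{k-4}B\,\|y\|^2/[k]$. Substitute (4) and (5), keep the two largest summands in (5), and cancel $(N-t)^2$. ∎

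## 5. Proof of Theorem B

By Lemma 1, it suffices to show that (3) fails in the relevant ranges.

**Part 1.** If $N$ is not isolated in the spectrum, then (3) holds at $t=N$ by continuity. At that point
$$M=\frac{c^2}{N-2},\qquad 2q\le C\le\frac{2N\delta}{c^2},$$
so $M^2C\le2\delta$. We have $B\le\frac32C$ for odd $k\ge5$, and $B\le\frac32qC$ for even $k\ge6$. In both cases (3) implies
$$[k]^4\le3\delta q^{2k-9}\{k+1\}[k+2].$$
Put $r=q^{-2}$ and $g_j=1+r+\dots+r^{j-1}$, so that $[j]=q^{j-1}g_j$. The inequality becomes
$$g_k^4\le3r(1+r)(1+r^{k+1})g_{k+2}\le3r(1+r)(1+r^2)^2g_k .$$
But $g_k^3\ge(1+r)^3(1+r^2)^3\ge4r(1+r)(1+r^2)^2$, a contradiction.

So the spectral projection $e$ of $\chi$ at $N$ belongs to $C_u(\mathcal C)$. It is nonzero in the trivial representation. From $\chi^me=N^me$ and $\|\chi_W\|_{\rm op}\le\dim W$, we get $\chi_We=(\dim W)e$ for every irreducible $W$. The existence of such a projection is equivalent to property (T) [PV, Section 5].

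**Part 2.** Put $x=q^2\ge2+\sqrt3$, so that $x^4>193$ and $x^5>723$. For $k\ge7$ and $j\ge5$ we have
$$[j]\ge0.998\,\frac{q^j}c,\quad[k+2]\le\frac{q^{k+2}}c,\quad\{k+1\}\le1.0001\,q^{k+1},\quad C\le1.011\,\frac{2t}c,\quad\frac{[k]}{[k-1]}\le1.001\,q.$$
Put $L_j=[j]_s+[j-2]_s/x$. Then (3) implies
$$L_k^2\le\begin{cases}1.02\,M^2q^{k-1}(2t+x-1),&k\text{ odd},\\ 2.04\,M^2q^k\,t,&k\text{ even}.\end{cases}\tag{7}$$

For $j\ge2$, the function $[j]_s/s$ is nondecreasing on $s\ge2$, because the roots of $[j]_s$ are symmetric and lie in $(-2,2)$. After division by $t$, the left side of (7) is therefore nondecreasing in $t$, while the right side is decreasing. So we may assume $t=(N+3)/2$.

For this value, $t-2\ge\delta$, and hence $\mu^2\ge q$, where we take $\mu>1$. Since $L_{j+2}\ge\mu^2L_j$, inequality (7) for $k+2$ implies (7) for $k$. It remains to refute (7) for $k=8$ and $k=7$.

Put $v=t-2\ge5/2$ and $w=N-2=2v-1\ge4$. From $x+x^{-1}=w$ we get $w-\frac12<x<w$ and $x^2<w^2-2$. Thus
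$$Mx^2<\frac{(w^2-2)(w^2-\frac w2-\frac52)}{w^2+w}=w^2-\frac{3w}2-3+\frac{4w+5}{w^2+w}\le4v^2-7v+0.55 .$$
On the other hand,
$$L_8/s=v^3-2v+\frac{v^2-1}x\ge v^3-\frac{3v}2 .$$
For $v\ge5/2$,
$$v^3-1.5v-1.43\,(4v^2-7v+0.55)=v(v-2.86)^2+0.3304\,v-0.7865>0 .$$
Hence $L_8>1.43\,sMx^2$. Since $1.43^2>2.04$, this refutes (7) for $k=8$.

Finally, $sL_7=L_8+L_6\ge(1+1/v)L_8$, so
$$L_7^2>1.02\,M^2x^3\cdot2x(1+2/v).$$
We have $x(1+4/v)>(2v-\frac32)(1+4/v)>2v+3=2t-1$. Therefore $2x(1+2/v)>2t+x-1$, which refutes (7) for $k=7$. ∎

## 6. Levels at most six

For $G\supset S_N$, the next result is due to Freslon–Speicher at level five and to McCarthy at level six [Mc]. We give a proof by hand.

**Proposition 6.** *Let $N\ge6$ and $G\subset S_N^+$. Suppose that $P_m$ consists of $S_N$-invariant vectors for $m\le6$. Then either $G$ is classical or $k\ge7$.*

*Proof.* An uncappable vector is orthogonal to every partition vector having a singleton, or having two cyclically adjacent points in one block. Every partition of 1, 2, 3 or 5 points is of this kind. So $k\notin\{1,2,3,5\}$. If $k=4$, then $P_4$ contains the only crossing partition of four points, and $C(G)$ is commutative.

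Suppose that $k=6$. We work in the planar algebra of $S_N$, where adding a string on the right is alternately restriction to $S_{N-1}$ and induction to $S_N$. Let $\langle\lambda\rangle$ be the irreducible representation of $S_N$ with Young diagram $(N-|\lambda|,\lambda)$, and let $d_\lambda$ be its dimension. Primes refer to $S_{N-1}$. The branching rule gives
$$f_3=\langle1\rangle',\qquad f_4=\langle2\rangle+\langle11\rangle,\qquad f_5=\langle1\rangle'+\langle2\rangle'+\langle11\rangle',$$
$$f_6=\langle1\rangle+\langle2\rangle+\langle11\rangle+\langle3\rangle+2\langle21\rangle+\langle111\rangle .$$
Let $z\le f_5$ be the projection onto $\langle1\rangle'$. Then $\operatorname{Tr}z=[4]$ and $z\otimes1\cong\langle1\rangle+\langle2\rangle+\langle11\rangle$. For $\lambda\in\{1,2,11\}$, let $W_\lambda\le f_6$ be the projection onto $\langle\lambda\rangle$. Put
$$\rho=\frac{[6]}{[4]}=\frac{(N-1)(N-3)}{N-2},\qquad D_\lambda=\rho\operatorname{Tr}(W_\lambda(z\otimes1)).$$
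If $W\le f_6$ is a projection in $P_6$, its right partial trace is a multiple of $f_5$. Hence
$$\operatorname{Tr}W=\rho\operatorname{Tr}(W(z\otimes1))=\sum_{W_\lambda\le W}D_\lambda.\tag{8}$$

We now compute $D_\lambda$. Since $\langle1\rangle$ does not occur in $f_4$, we have $D_1=\rho d_1$. For $\lambda\in\{2,11\}$, let $U_\lambda\le f_4$ be the projection onto $\langle\lambda\rangle$. Taking the $\langle\lambda\rangle$-isotypic part of (1) with $m=5$ gives
$$d_\lambda=\operatorname{Tr}(W_\lambda(z\otimes1))+\frac{[5]}{[6]}\operatorname{Tr}((U_\lambda\otimes1)z).$$
The object $U_\lambda\otimes1$ contains $\langle1\rangle'$ once. Taking the $\langle1\rangle'$-isotypic part of (1) with $m=4$ gives
$$[4]=\operatorname{Tr}((U_\lambda\otimes1)z)+\frac{[4]}{[5]}d_\lambda .$$
Since $[5]=d_2+d_{11}$, we conclude that
$$D_1=\rho(N-1),\qquad D_2=\rho d_2-d_{11},\qquad D_{11}=\rho d_{11}-d_2,$$
where $d_2=N(N-3)/2$ and $d_{11}=(N-1)(N-2)/2$. The number $N-2$ is coprime to $(N-1)(N-3)$ and does not divide $N$. So neither $D_1$ nor $D_2$ is an integer.

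By (F2), $f_6$ splits into two nonzero representations of $G$. By (8), each contains at least one $W_\lambda$, so one of them contains exactly one. Its dimension is an integer, so this must be $W_{11}$. The rest of that representation has dimension
$$D_{11}-d_{11}=d_{21}+\tfrac16(N-1)(N-3)(N-5),$$
and is contained in $\langle3\rangle+2\langle21\rangle+\langle111\rangle$. Here
$$d_3=\tfrac16N(N-1)(N-5),\quad d_{111}=\tfrac16(N-1)(N-2)(N-3),\quad d_{21}=\tfrac13N(N-2)(N-4).$$
The required dimension lies strictly between $d_{21}$ and $d_{21}+d_3$. Since $d_3<d_{111}$ and $d_3+d_{111}=d_{21}-1$, no subrepresentation has such a dimension. ∎

## 7. Two results needed for $N=6$

**Proposition 7.** *If $G\subset S_N^+$ is finite, the moments $h(\chi^m)$ with $m\le6$ cannot all be the Catalan numbers.*

*Proof.* Suppose that they are. The Haar state of a finite quantum group is the normalized trace of the regular representation of $C(G)$. The characteristic polynomial of $\chi$ in this representation has rational coefficients, since the power sums of its roots are integers. The roots are nonnegative. They are algebraic integers, since the fusion ring is a finitely generated $\mathbb Z$-module.

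Let $\nu_0$ and $\nu_1$ be the proportions of roots equal to $0$ and $1$. Siegel [Si] proved that the mean of the conjugates of a totally positive algebraic integer other than $1$ is at least $3/2$. As in Thompson's argument on character values, this gives
$$1=h(\chi)\ge\nu_1+\tfrac32(1-\nu_0-\nu_1),\qquad\text{that is,}\qquad3\nu_0+\nu_1\ge1 .$$
The polynomials $1$, $b_1=t-1$, $b_2=t^2-3t+1$ and $b_3=t^3-5t^2+6t-1$ are orthonormal for the Catalan moments. Put $F=1-2b_1+3b_2-3b_3$. Then $F(0)=9$ and $F(1)=-5$, so
$$23=h(F(\chi)^2)\ge81\nu_0+25\nu_1\ge25(3\nu_0+\nu_1)\ge25,$$
a contradiction. ∎

**Proposition 8.** *If $P$ has index greater than $4$, infinite depth, and level $7\le k<\infty$, then $\lim_m(\dim P_m)^{1/m}>9/2$.*

*Proof.* The limit is the squared norm of each of the two principal graphs. Suppose that it is at most $9/2$, and let $\Gamma$ be either graph. For every finitely supported function $\xi\ge0$ on the vertices,
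$$Q(\xi)=2\sqrt2\sum_{\text{edges }ab}\xi(a)\xi(b)-3\sum_a\xi(a)^2\le0 .$$
We build test functions by giving certain *core* vertices the value 1. The contributions to $Q$ are as follows, and further edges can only increase $Q$.

* A core vertex contributes $-3$, and an edge between core vertices contributes $2\sqrt2$.
* A path of $l$ new vertices attached to a core vertex, with values $2^{-j/2}$, contributes $1-2^{-l}$. This exceeds $0.98$ for $l\ge6$.
* A new vertex attached to a core vertex by $m$ edges, with value $m\sqrt2/3$, contributes $2m^2/3$.

Up to the vertex $o=f_{k-1}$, the graph $\Gamma$ is a path of length $k-1\ge6$, which we call the tail. There is no multiple edge: its shallower endpoint as core, with a path back to the root, would give $Q>-3+0.98+\frac83>0$.

Since $\Gamma$ is infinite and locally finite, it contains an infinite ray $o,a,a',\dots$ of increasing depth. In each configuration below, the tail and a long piece of this ray supply two attached paths.

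If $o$ had three neighbours at depth $k$, the core $\{o\}$ would give $Q>-3+1.96+\frac43>0$. As $f_k$ is reducible, $o$ has exactly two such neighbours, $a$ and $b$. The following configurations are also impossible.

| Configuration | Core | Lower bound for $Q$ |
|---|---|---|
| $b$ is adjacent to $a'$ | $o,a,b,a'$ | $-12+8\sqrt2+1.96>0$ |
| $a$ has a neighbour other than $a'$ at depth $k+1$ | $o,a$ | $-6+2\sqrt2+1.96+\frac43>0$ |
| $b$ has two neighbours other than $a'$ at depth $k+1$ | $o,b$ | $-6+2\sqrt2+1.96+\frac43>0$ |

So in both graphs there are two vertices at depth $k$. Each has at most one deeper neighbour, and they have no common deeper neighbour. This is excluded by Ocneanu's triple point obstruction [Ha]. Here is a proof in our notation.

Write $f_k=p_1+p_2$ with $p_i$ irreducible. Then
$$p_i\otimes1\cong f_{k-1}\oplus r_i,\qquad f_{k+1}\cong f_{k-1}\oplus r_1\oplus r_2,$$
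where each $r_i$ is zero or irreducible of depth $k+1$, and the nonzero summands are inequivalent. By Lemma 4, the elements $f_{k+1}$, $\alpha(S)$ and $\beta(S')$ are linearly independent when $S,S'\neq0$. Hence both $r_i$ are nonzero.

In the opposite shading write $f_k=p_1'+p_2'$. Taking conjugates, the description of the graphs also applies to tensoring on the left. After relabelling, $1\otimes p_i'\cong f_{k-1}\oplus r_i$. In particular $\operatorname{Tr}p_i=\operatorname{Tr}p_i'$. Each $r_i$ has multiplicity one in $X_{k+1}$, so as a projection it lies under both $p_i\otimes1$ and $1\otimes p_i'$. Put
$$S=\frac{p_1}{\operatorname{Tr}p_1}-\frac{p_2}{\operatorname{Tr}p_2},\qquad S'=\frac{p_1'}{\operatorname{Tr}p_1}-\frac{p_2'}{\operatorname{Tr}p_2}.$$
Then $\alpha(S)-\beta(S')$ vanishes on $r_1$ and $r_2$. It is traceless, so it also vanishes on the remaining irreducible summand. This contradicts (2). ∎

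## 8. Proof of Theorem A

Let $N\ge6$, and suppose that $S_N\subsetneq G\subsetneq S_N^+$. Then $G$ is not classical, and its level is finite. By Proposition 6, $7\le k<\infty$.

**The case $N\ge7$.** Evaluation at a transposition is a character of $C(G)$ sending $\chi$ to $N-2$. Since $(N+3)/2\le N-2<N$, this contradicts Theorem B(2).

**The case $N=6$.** By Theorem B(2), the spectrum of $\chi$ lies in $[0,9/2)\cup\{6\}$. Let $e\in C(G)$ be the spectral projection at $6$. From $\sum_ie(1-u_{ii})e=0$ we get $u_{ij}e=\delta_{ij}e$. Hence $h(\chi_We)=(\dim W)h(e)$ for every irreducible $W$. The characters are orthonormal, so Bessel's inequality gives
$$h(e)^2\sum_W(\dim W)^2\le h(e).$$
By Proposition 7, $G$ is infinite. Thus $P$ has infinite depth and $h(e)=0$. It follows that $\dim P_m=h(\chi^m)\le(9/2)^m$ for all $m$, contradicting Proposition 8. ∎

## 9. Proof of Corollary C

**Part 1.** Let $G$ be the Hopf image. Its intertwiners are exactly the maps that intertwine the tensor powers of every magic unitary $U$ in the support [BB2]. If $\xi\in\operatorname{Fix}_G(u^{\otimes p})$, applying this to $U$ and to $\sigma U$ gives $\sigma^{\otimes p}\xi=\xi$ for all $\sigma\in S_N$. So $S_N\subset G$. Since $C(G)$ is noncommutative, Theorem A gives $G=S_N^+$.

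By [BN, Proposition 3.1], $c_p^r$ is the ordinary trace of $T_p^r$. Here $T_p$ is the contraction obtained from $U^{\otimes p}$ by taking normalized traces of the entries and integrating. Suppose that $T_p\xi=\lambda\xi$ with $|\lambda|=1$ and $\xi\ne0$. Equality in the Cauchy–Schwarz inequality gives $U^{\otimes p}(\xi\otimes1)=\lambda\,\xi\otimes1$ on the support. Then $\xi\xi^*$ is an intertwiner, so $\xi$ spans a one-dimensional representation of $S_N^+$, which must be trivial. Thus $\lambda=1$, and $c_p^r$ converges to $\dim\operatorname{Fix}(u^{\otimes p})$, the $p$th Catalan number.

It remains to see that $\mathcal X_N$ contains a matrix with noncommuting entries. By Hall's theorem, the identity and the permutation $(12)(34\cdots N)$ are the first two rows of a Latin square. Replace the symbol $i$ by the projection onto the basis vector $\varepsilon_i$. In the upper left $2\times2$ block, use $(\varepsilon_1\pm\varepsilon_2)/\sqrt2$ in place of $\varepsilon_1,\varepsilon_2$. The result is a flat magic unitary with noncommuting entries.

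**Part 2.** The group $A_N$ is 6-transitive, so Proposition 6 applies. If $G$ is neither classical nor $S_N^+$, then $7\le k<\infty$. A 3-cycle has $N-3\ge(N+3)/2$ fixed points, contradicting Theorem B(2).

**Part 3.** Let $O_n^*\subset G\subsetneq O_n^+$. The spaces $P_m=\operatorname{End}_G(u^{\otimes m})$ form a subfactor planar algebra with $\delta=n$. It determines $G$, because $-1\in G$, so its level is finite. It is contained in the planar algebra of $O_n^*$, which is that of $U_n$ acting on $\mathbb C^n\otimes\overline{\mathbb C^n}\otimes\mathbb C^n\otimes\cdots$ [BV]. Hence $k\ge3$.

The values $(\operatorname{tr}g)^2$, for $g\in SO_n$, accumulate at $n^2$. By Theorem B(1), $k\le4$.

Suppose that $k=4$. In the mixed tensor notation for $U_n$,
$$f_3=(2;1)+(11;1),\qquad f_4=(1;1)+\sum_{\lambda,\lambda'\in\{2,11\}}(\lambda;\lambda'),$$
where $(\lambda;\lambda')$ lies in $(\lambda;1)\otimes\overline{\mathbb C^n}$, and $(11;11)$ is zero for $n=3$. Since $f_4$ is reducible for $G$, it has a nonzero $G$-subrepresentation $W$ not containing $(1;1)$. Its right partial trace is a multiple of $f_3$. Hence the sum of the ratios $2\dim(\lambda;\lambda')/\dim(\lambda;1)$, over the $\lambda'$ with $(\lambda;\lambda')\subset W$, is positive and independent of $\lambda$. By Weyl's formula these ratios are
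$$\lambda=2:\quad a=n+1-\tfrac2{n+2},\quad b=n-1-\tfrac2n;$$
$$\lambda=11:\quad a'=n+1-\tfrac2n,\quad b'=n-1-\tfrac2{n-2}.$$
As $a>a'>b>b'\ge0$, the only possible equality of positive subset sums is $a=a'+b'$. But $0<a-a'<1$, whereas $b'=0$ or $b'\ge2$.

So $k=3$. The 3-box space of $O_n^*$ has dimension 6 and $\dim TL_3=5$, so $P_3$ is the whole of that space. It contains the intertwiner defining $O_n^*$, and therefore $G=O_n^*$. ∎
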